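\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\del}{\partial}
\newcommand{\gr}{\nabla}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\supp}{supp}

\title[Perimeter minimizers with degenerate anisotropy]
{Regularity of perimeter minimizers with degenerate anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

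\begin{abstract}
If the modulus of convexity $\omega$ of an anisotropy $\Phi$ on $\R^n$ satisfies $\int_0\log\log(1/\omega)<\infty$, then almost minimizers of the $\Phi$-perimeter are Lipschitz subgraphs wherever they are close to a half-space, and their singular set has dimension at most $n-2$. Neither ellipticity nor differentiability of $\Phi$ is assumed. This covers the $\ell^p$ norms for $1<p<\infty$ and all Wulff shapes of class $C^{1,\gamma}$, with or without facets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The regularity theory of hypersurfaces of least area goes back to De Giorgi \cite{DG}. He proved that a set of least perimeter in $\R^n$ has smooth boundary wherever it is close enough to a half-space. In a crystal or in a normed space, the cost of an interface depends on its orientation, and the perimeter is replaced by
\begin{equation}\label{eq:per}
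P_\Phi(E;U)=\int_{U\cap\del^*E}\Phi(\nu_E)\,d\HH^{n-1}.
\end{equation}
Here $\del^*E$ is the reduced boundary of $E$ and $\nu_E$ is its outer normal. Almgren \cite{Alm} extended De Giorgi's theorem to smooth anisotropies $\Phi$ that are \emph{elliptic}, meaning that
\begin{equation}\label{eq:ell}
C^{-1}|\zeta|^2\le D^2\Phi(\xi)\zeta\cdot\zeta\le C|\zeta|^2
\qquad\text{for }|\xi|=1,\ \zeta\perp\xi .
\end{equation}
Schoen, Simon and Almgren \cite{SSA} showed that the singular set is then $\HH^{n-3}$-negligible. Other proofs, and extensions to almost minimizers, are due to Bombieri \cite{Bom}, Schoen--Simon \cite{SS} and Duzaar--Steffen \cite{DuSt}. The weakest hypothesis that we know of is that of Figalli \cite{Fig}, who needs only $\Phi\in C^{1,1}$ together with \eqref{eq:ell} almost everywhere.

Many natural anisotropies violate \eqref{eq:ell}. For the $\ell^p$ norm, the lower bound fails if $p>2$ and the upper bound fails if $p<2$. If the equilibrium crystal has a facet, then $\Phi$ is not even differentiable. The problem of finding what remains of De Giorgi's theorem in such cases is the subject of this paper.

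Let $n\ge2$ and let $\Phi:\R^n\to[0,\infty)$ be convex and positively $1$-homogeneous, with
\begin{equation}\label{eq:L}
L^{-1}|\xi|\le\Phi(\xi)\le L|\xi|
\end{equation}
for some $L\ge1$. It need not be even. Its modulus of convexity is
\[
\omega(s)=\inf\big\{\Phi(\xi)+\Phi(\zeta)-\Phi(\xi+\zeta):\ |\xi|=|\zeta|=1,\ |\xi-\zeta|\ge s\big\},\qquad 0\le s\le2 .
\]
The structure condition that replaces \eqref{eq:ell} is
\begin{equation}\label{eq:loglog}
\int_0^1\log\log\Big(3+\frac1{\omega(s)}\Big)\,ds<\infty .
\end{equation}
It holds whenever $\omega(s)\ge cs^q$ for some $c,q>0$. The model cases are the $\ell^p$ norms with $1<p<\infty$, and the anisotropies whose Wulff shape
$W=\{\sigma:\ \sigma\cdot\xi\le\Phi(\xi)\text{ for all }\xi\}$
is of class $C^{1,\gamma}$; see Remark \ref{rem:examples}.

Let $\Om\subset\R^n$ be open, $\Lambda\ge0$ and $0<\alpha\le1$. A set $E$ of locally finite perimeter in $\Om$ is a \emph{$(\Lambda,\alpha)$-minimizer} if
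\begin{equation}\label{eq:min}
P_\Phi(E;B_r(x))\le P_\Phi(F;B_r(x))+\Lambda r^{n-1+\alpha}
\qquad\text{whenever } E\triangle F\Subset B_r(x)\Subset\Om .
\end{equation}
Locally, this class contains the sets with prescribed anisotropic curvature in $L^q$, $q>n$, and the volume-constrained minimizers of $P_\Phi$ plus a bounded potential.

Without ellipticity, the available results are of a special nature. Taylor \cite{Tay} studied crystalline problems, in which $W$ is a polytope. Ambrosio, Novaga and Paolini \cite{ANP} developed a regularity theory for general anisotropies in the plane; see also \cite{NP}. Figalli and Maggi \cite{FM} showed in every dimension that small crystals are uniformly close to the Wulff shape. More is known for degenerate \emph{non-parametric} problems. We mention the Lipschitz bound for orthotropic $p$-harmonic functions \cite{BBLV}, the planar theory of \cite{DSS}, and the gradient estimates of Koch and Sch\"affner \cite{KS}. There the unknown is a graph from the start, which is precisely what has to be proved here. For $n\ge3$ it was not known, to our knowledge, whether a minimizer of the $\ell^p$-perimeter is a graph near each point of its reduced boundary.

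We call $E$ a \emph{$\theta$-subgraph} in a ball $B$, in the direction of a unit vector $e$, if
\[
E\cap B=\{x'+se:\ x'\in e^\perp,\ s<g(x')\}\cap B
\]
up to a null set, for some $\theta$-Lipschitz function $g:e^\perp\to\R$. The first main result says that flatness implies this property.

\begin{Thm}\label{thm:main1}
Let $\Phi$ satisfy \eqref{eq:L} and \eqref{eq:loglog}. For every $0<\theta<1$ there is $\eps=\eps(n,L,\omega,\alpha,\theta)>0$ with the following property. Let $E$ be a $(\Lambda,\alpha)$-minimizer in $\Om$, let $B_r(x_0)\Subset\Om$, and let $H=\{x:(x-x_0)\cdot e<0\}$ with $|e|=1$. If
\begin{equation}\label{eq:flat}
r^{-n}\big|(E\triangle H)\cap B_r(x_0)\big|+\Lambda r^\alpha\le\eps,
\end{equation}
then $E$ is a $\theta$-subgraph in $B_{r/2}(x_0)$ in the direction $e$.
\end{Thm}

Let $\Sigma$ be the set of points of $\del E\cap\Om$ near which $E$ is not a Lipschitz subgraph in any direction. It is relatively closed in $\Om$.

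\begin{Cor}\label{cor:partial}
Let $\Phi$ and $E$ be as in Theorem \ref{thm:main1}. Then $\Sigma\cap\del^*E=\emptyset$, and $\nu_E$ is continuous on $\del^*E$.
\end{Cor}

The second main result bounds the size of $\Sigma$. It involves an exponent $0\le\beta\le1$ such that
\begin{equation}\label{eq:beta}
\Phi(\xi+\zeta)+\Phi(\xi-\zeta)-2\Phi(\xi)\le M|\zeta|^{1+\beta}
\qquad\text{for }|\xi|=1,\ |\zeta|\le\tfrac12 .
\end{equation}
This always holds with $\beta=0$ and $M=2L$. It holds with $\beta>0$ if $\Phi$ is $C^{1,\beta}$ away from the origin.

\begin{Thm}\label{thm:main2}
Let $n\ge3$, let $\Phi$ satisfy \eqref{eq:L}, \eqref{eq:loglog} and \eqref{eq:beta}, and let $E$ be a $(\Lambda,\alpha)$-minimizer in $\Om$. Then
\[
\dim_{\HH}\Sigma\le\dim_{\HH}\big(\Om\cap\del E\setminus\del^*E\big)\le n-2-\beta .
\]
If $\Lambda=0$, then $\Sigma$ has locally finite $\HH^{n-2-\beta}$ measure. If $n=3$ and $\beta=1$, then $\del E\cap\Om$ is a $C^1$ surface.
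\end{Thm}

\begin{Cor}\label{cor:lp}
Let $n\ge3$ and $1<p<\infty$. The boundary of a $(\Lambda,\alpha)$-minimizer of the $\ell^p$-perimeter is a Lipschitz hypersurface outside a relatively closed set of dimension at most $n-1-\min(p,2)$. If $n=3$ and $p\ge2$, it is of class $C^1$ everywhere.
\end{Cor}

These results show that partial regularity depends only on a very weak form of strict convexity. Condition \eqref{eq:loglog} is close to optimal. It allows $\log\log(1/\omega(s))$ to grow like $s^{-b}$ for every $b<1$, and Proposition \ref{prop:sharp} shows that Theorem \ref{thm:main1} is false for $b=1$.

The classical proofs approximate $\del E$ by the graph of a solution to a uniformly elliptic equation, and there is no such equation here. Our argument instead resembles the scheme of Citti and Mukherjee \cite{CM} for sub-elliptic equations, which builds on \cite{Zho,MZ}. Their Caccioppoli inequalities contain an error term, made of commutators, that the ellipticity does not control. They remove it by a \emph{reverse inequality}, which bounds the error by the very derivatives that are being estimated. They handle the degeneracy by a \emph{truncation}, going back to Tolksdorf \cite{Tol}, which confines the gradient to a band of values. De Giorgi's iteration then concludes.

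None of their estimates applies to sets, but each of the three steps has a counterpart. We truncate the normal by a convex cone and estimate the area of the part of $\del^*E$ where the normal leaves the cone. Rearranging $E$ along parallel lines gives a Caccioppoli inequality for this area. It involves only pairs of normals on opposite sides of a band of width $\delta$, so that $\Phi$ enters only through $\omega(\delta)$. The error term is the volume moved by the rearrangement. A reverse inequality bounds this volume by the power $n/(n-1)$ of the truncated area, and the iteration closes.

Several other ingredients have precedents. Rearrangement along lines is classical for non-parametric minimal surfaces \cite[Chapter 14]{Giu}. Cones of monotonicity were used for minimal surfaces by Caffarelli and C\'ordoba \cite{CC}, and an iteration that makes an excess vanish identically appears in \cite{Fig}. The comparison with cut-off translations behind Theorem \ref{thm:main2} is that of Savin--Valdinoci \cite{SV} and Cinti--Serra--Valdinoci \cite{CSV}.

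Section \ref{sec:prelim} fixes the notation and recalls the facts that we cite. Section \ref{sec:apriori} contains the Caccioppoli and reverse inequalities. Theorem \ref{thm:main1} and its sharpness are proved in Section \ref{sec:lip}, and Theorem \ref{thm:main2} in Section \ref{sec:sing}, which ends with the questions left open.

\section{Notations and Preliminaries}\label{sec:prelim}

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $n$ and $L$. We write $\nu=\nu_E$ and let $\mu$ be the restriction of $\HH^{n-1}$ to $\del^*E$, so that $D\one_E=-\nu\mu$. Let $S(E)$ be the set of points all of whose neighbourhoods meet $E$ in positive measure. We use the measure-theoretic boundary $\del E=S(E)\cap S(E^c)$, which is the support of $\mu$.

\subsection{Anisotropic perimeters}
We use four standard facts; see \cite{AFP,Mag}.

\smallskip
(a) \emph{Reduced boundary.} A point $x\in\del E$ belongs to $\del^*E$ if the $\mu$-averages of $\nu$ over $B_r(x)$ converge to a unit vector $\nu(x)$ as $r\to0$. In that case $r^{1-n}\mu(B_r(x))$ has a positive limit. Also $r^{-n}|(E\triangle H)\cap B_r(x)|\to0$, where $H$ is the half-space through $x$ with outer normal $\nu(x)$.

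\smallskip
(b) \emph{Coarea.} For a vector measure $m$ put $\Phi(m)=\Phi(dm/d|m|)\,|m|$. Its value on a Borel set $V$ is the supremum of $\int_V\sigma\cdot dm$ over Borel maps $\sigma$ with values in $W$. Hence $m\mapsto\Phi(m)$ is subadditive and satisfies Jensen's inequality for averages of measures. For $f\in BV(U)$ we have
\[
\Phi(-Df)(U)=\int_\R P_\Phi(\{f>s\};U)\,ds .
\]

(c) \emph{Slicing} \cite[Section 3.11]{AFP}. Let $|z|=1$ and let $U\Subset\Om$ be open and convex. For a.e.\ $x'\in z^\perp$, the line $x'+\R z$ meets $U\cap\del^*E$ in finitely many points, which we call \emph{crossings}, and $\nu\cdot z\ne0$ at each of them. Along this line, inside $U$, the function $\one_E$ agrees a.e.\ with a step function that jumps exactly at the crossings. In the direction of $z$, it jumps from $1$ to $0$ if $\nu\cdot z>0$, and from $0$ to $1$ if $\nu\cdot z<0$. For Borel $\varphi\ge0$,
\begin{equation}\label{eq:slice}
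\int_U\varphi\,|\nu\cdot z|\,d\mu=\int_{z^\perp}\ \sum_{\text{crossings $x$ on }x'+\R z}\varphi(x)\ dx' .
\end{equation}

(d) \emph{Change of variables} \cite[Proposition 17.1]{Mag}. If $\Psi$ is a smooth diffeomorphism with $\det D\Psi>0$, then
\[
P_\Phi(\Psi(E);\Psi(U))=\int_U\Phi\big(\det(D\Psi)(D\Psi)^{-T}\nu\big)\,d\mu .
\]

The modulus $\omega$ is nondecreasing and at most $2L$. By \eqref{eq:loglog}, it is positive on $(0,2]$.

\begin{Lem}\label{lem:convex}
For nonzero $\xi,\zeta$, with directions $\hat\xi=\xi/|\xi|$ and $\hat\zeta=\zeta/|\zeta|$, we have
\begin{equation}\label{eq:pair}
\Phi(\xi)+\Phi(\zeta)-\Phi(\xi+\zeta)\ge\min(|\xi|,|\zeta|)\,\omega(|\hat\xi-\hat\zeta|).
\end{equation}
For each unit vector $e$ there is $\sigma_e$, with $|\sigma_e|\le L$ and $\sigma_e\cdot e=\Phi(e)$, such that
\begin{equation}\label{eq:support}
\Phi(\xi)-\sigma_e\cdot\xi\ge\omega(|\xi-e|)\qquad\text{for }|\xi|=1 .
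\end{equation}
\end{Lem}

\begin{proof}
Put $b=\min(|\xi|,|\zeta|)$. Subadditivity applied to
$\xi+\zeta=b(\hat\xi+\hat\zeta)+(|\xi|-b)\hat\xi+(|\zeta|-b)\hat\zeta$
gives \eqref{eq:pair}. Let $\sigma_e\in W$ be a subgradient of $\Phi$ at $e$. Then $\Phi(\xi+e)\ge\sigma_e\cdot\xi+\Phi(e)$, which gives \eqref{eq:support}.
\end{proof}

\begin{Rem}\label{rem:examples}
For the $\ell^p$ norm, the inequalities of Clarkson and Hanner give $\omega(s)\ge cs^{\max(p,2)}$, and \eqref{eq:beta} holds with $\beta=\min(1,p-1)$.

If $\del W$ is of class $C^{1,\gamma}$, then $\omega(s)\ge cs^{1+1/\gamma}$, with $c$ depending on $W$. To see this, take unit vectors $\xi\ne\pm\zeta$ and a point $\sigma\in\del W$ with outer normal in the direction $\xi+\zeta$. Then $\Phi(\xi)+\Phi(\zeta)-\Phi(\xi+\zeta)\ge\Phi(\xi)-\sigma\cdot\xi$. The component of $\xi$ tangent to $\del W$ at $\sigma$ has length $|\xi-\zeta|/2$. Moving along $\del W$ by a small tangential distance $\ell$ in that direction increases the scalar product with $\xi$ by at least $\ell|\xi-\zeta|/2-C\ell^{1+\gamma}$. Now take $\ell=c|\xi-\zeta|^{1/\gamma}$.
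\end{Rem}

\subsection{Almost minimizers}
From now on $E$ is a $(\Lambda,\alpha)$-minimizer in $\Om$.

\begin{Lem}\label{lem:comp}
Let $B_R\Subset\Om$. If $f\in BV(B_R;[0,1])$ equals $\one_E$ outside a compact subset of $B_R$, then
\begin{equation}\label{eq:comp1}
P_\Phi(E;B_R)\le\Phi(-Df)(B_R)+\Lambda R^{n-1+\alpha}.
\end{equation}
If $\eta\in C^1_c(B_R;[0,1])$, and $g$ is a $BV$ function near $\supp\eta$ with values in $[0,1]$, then
\begin{equation}\label{eq:comp2}
\int\eta\,\Phi(\nu)\,d\mu\le\int\eta\,d\Phi(-Dg)+L\int|\gr\eta|\,|g-\one_E|\,dx+\Lambda R^{n-1+\alpha}.
\end{equation}
\end{Lem}

\begin{proof}
For \eqref{eq:comp1}, use the sets $\{f>s\}$, $0<s<1$, in \eqref{eq:min} and integrate by (b). For \eqref{eq:comp2}, take $f=(1-\eta)\one_E+\eta g$. Apply subadditivity to
$Df=(1-\eta)D\one_E+\eta Dg+(g-\one_E)\gr\eta\,dx$.
\end{proof}

The density estimates are well known, and we include the short proof.

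\begin{Lem}\label{lem:dens}
There is $c_0=c_0(n,L)\in(0,1)$ such that the following holds if $B_r(x)\Subset\Om$ and $\Lambda r^\alpha\le c_0$. We have $\mu(B_{r/2}(x))\le Cr^{n-1}$. If $x\in S(E)$, then $|B_r(x)\cap E|\ge c_0r^n$. If $x\in S(E^c)$, then $|B_r(x)\setminus E|\ge c_0r^n$.
\end{Lem}

\begin{proof}
Let $B_s(y)\Subset\Om$ and $v(y,s)=s^{-n}|E\cap B_s(y)|$. Use \eqref{eq:comp2} in $B_s(y)$ with $g=0$, with $\eta=1$ on $B_{s/2}(y)$, and with $|\gr\eta|\le4/s$. This gives
\[
\int\eta\,d\mu\le Cs^{n-1}\big(v(y,s)+\Lambda s^\alpha\big),
\]
and hence the upper bound. The Sobolev inequality for $\eta\one_E$ now yields
\[
v(y,s/2)\le C\big(v(y,s)+\Lambda s^\alpha\big)^{n/(n-1)}.
\]
So for a small $c_*=c_*(n,L)$, the two bounds $v(y,s)\le c_*$ and $\Lambda s^\alpha\le c_*$ pass from $s$ to $s/2$. When they hold, $y$ is therefore not a density point of $E$.

Put $c_0=2^{-n}c_*$. If $|E\cap B_r(x)|<c_0r^n$, the two bounds hold with $s=r/2$ at every $y\in B_{r/2}(x)$. Thus $|E\cap B_{r/2}(x)|=0$ and $x\notin S(E)$. The same argument applies to $E^c$, which is an almost minimizer for $\xi\mapsto\Phi(-\xi)$.
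\end{proof}

\section{Apriori Estimates}\label{sec:apriori}

We measure the tilt of $\del^*E$ by the excess
\[
\Exc(x,r,e)=r^{1-n}\int_{B_r(x)}\omega(|\nu-e|)\,d\mu,
\qquad
\Exc(x,r)=\inf_{|e|=1}\Exc(x,r,e).
\]

\subsection{Caccioppoli type inequalities}
The first inequality bounds the excess by the distance to a half-space.

\begin{Lem}\label{lem:cacc}
Let $B_r(x_0)\Subset\Om$ and $H=\{x:(x-x_0)\cdot e<0\}$ with $|e|=1$. Then
\[
\Exc(x_0,3r/4,e)\le C\big(r^{-n}|(E\triangle H)\cap B_r(x_0)|+\Lambda r^\alpha\big).
\]
\end{Lem}

\begin{proof}
Let $\eta\in C_c^1(B_r(x_0);[0,1])$ equal $1$ on $B_{3r/4}(x_0)$, with $|\gr\eta|\le8/r$. By the divergence theorem,
\[
\int\eta\,d\Phi(-D\one_H)=\int_H\sigma_e\cdot\gr\eta\,dx,
\qquad
\int\eta\,\sigma_e\cdot\nu\,d\mu=\int_E\sigma_e\cdot\gr\eta\,dx .
\]
Hence \eqref{eq:comp2} with $g=\one_H$ gives
\[
\int\eta\,\big(\Phi(\nu)-\sigma_e\cdot\nu\big)\,d\mu\le2L\int_{E\triangle H}|\gr\eta|\,dx+\Lambda r^{n-1+\alpha}.
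\]
We conclude by \eqref{eq:support}.
\end{proof}

The second inequality is the truncated one. Fix a unit vector $z$ and write $x=x'+sz$, where $x'=\pi x\in z^\perp$. Consider the disc and the cylinder
\[
D=\{x'\in z^\perp:|x'|<\varrho\},\qquad U=\{x'+sz:\ x'\in D,\ |s|<h\}.
\]
Suppose that
\begin{equation}\label{eq:caps}
\one_E=1\ \text{ a.e.\ in }U\cap\{s<-h/2\},
\qquad
\one_E=0\ \text{ a.e.\ in }U\cap\{s>h/2\}.
\end{equation}
The \emph{rearrangement of $E$ along $z$} is the set
\begin{equation}\label{eq:G}
G=\{x'+sz\in U:\ s<u(x')\},\qquad u(x')=-h+\int_{-h}^h\one_E(x'+sz)\,ds .
\end{equation}
Note that $|u|\le h/2$.

\begin{Lem}\label{lem:trunc}
Let $U\subset B_R\Subset\Om$ satisfy \eqref{eq:caps}, and let $0<\delta\le1$. Then
\begin{equation}\label{eq:trunc}
\delta\,\omega(\delta)\ \mu\big(\{x\in U:\ |x'|<\varrho/2,\ \nu\cdot z\le-\delta\}\big)
\le\frac{4L}{\varrho}\,|(E\triangle G)\cap U|+\Lambda R^{n-1+\alpha}.
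\end{equation}
\end{Lem}

\begin{proof}
By (c) and \eqref{eq:caps}, for a.e.\ $x'\in D$ the line $x'+\R z$ has an odd number of crossings in $U$. List them as $x_0,x_1,\dots,x_{2N}$ in the direction of $z$, where $N=N(x')$. Then $\nu(x_i)\cdot z$ is positive for even $i$ and negative for odd $i$. Define
\[
\xi_i=\frac{\nu(x_i)}{|\nu(x_i)\cdot z|},\qquad
J(x')=\sum_{i=0}^{2N}\Phi(\xi_i)-\Phi\Big(\sum_{i=0}^{2N}\xi_i\Big)\ge0 .
\]
By \eqref{eq:slice}, $J\in L^1(D)$. Fix $\eta_0\in C^1_c(D;[0,1])$ with $\eta_0=1$ for $|x'|\le\varrho/2$ and $|\gr\eta_0|\le4/\varrho$. We estimate $\int\eta_0J$ from below and from above.

For the lower bound, group $\xi_{2i-1}$ with $\xi_{2i}$. Subadditivity gives
\[
J\ge\sum_{i=1}^N\big(\Phi(\xi_{2i-1})+\Phi(\xi_{2i})-\Phi(\xi_{2i-1}+\xi_{2i})\big).
\]
All the $\xi_i$ have length at least $1$. If $\nu(x_{2i-1})\cdot z\le-\delta$, then $|\nu(x_{2i-1})-\nu(x_{2i})|\ge\delta$, so the $i$-th term is at least $\omega(\delta)$ by \eqref{eq:pair}. Using \eqref{eq:slice}, we obtain
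\begin{equation}\label{eq:Jlow}
\int_D\eta_0J\,dx'\ge\omega(\delta)\int_{U\cap\{\nu\cdot z\le-\delta\}}\eta_0(\pi x)\,|\nu\cdot z|\,d\mu .
\end{equation}
The right side of \eqref{eq:Jlow} is at least the left side of \eqref{eq:trunc}.

For the upper bound, fix $\chi\in C^1_c((-h,h);[0,1])$ equal to $1$ near $[-h/2,h/2]$. By \eqref{eq:caps}, $\chi(s)=1$ on $U\cap\supp\mu$. For $\varphi\in C^1_c(D)$, the divergence theorem and \eqref{eq:caps} give
\begin{equation}\label{eq:push}
\int_U\varphi(\pi x)\,\nu\,d\mu=\int_{E\cap U}\gr\big(\varphi(x')\chi(s)\big)\,dx=\int_D(u\gr\varphi+\varphi z)\,dx' .
\end{equation}
Let $m_k$ be even, nonnegative mollifiers on $z^\perp$ with shrinking supports. For large $k$, the function $u_k=m_k*u$ is defined and smooth near $\supp\eta_0$. There, \eqref{eq:push} with $\varphi=m_k(y'-\cdot)$ reads
\[
z-\gr u_k(y')=\int_Um_k(y'-\pi x)\,\nu\,d\mu .
\]
By \eqref{eq:slice}, the part of this integral over $\{\nu\cdot z\ne0\}$ equals $\int_Dm_k(y'-x')\sum_i\xi_i\,dx'$. Jensen's inequality, and then \eqref{eq:slice} again, give
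\begin{align*}
\Phi\big(z-\gr u_k(y')\big)
&\le\int_{U\cap\{\nu\cdot z=0\}}m_k(y'-\pi x)\,\Phi(\nu)\,d\mu+\int_Dm_k(y'-x')\,\Phi\Big(\sum_i\xi_i\Big)\,dx'\\
&=\int_Um_k(y'-\pi x)\,\Phi(\nu)\,d\mu-(m_k*J)(y').
\end{align*}

Now apply \eqref{eq:comp2} with $\eta=\eta_0(x')\chi(s)$ and $g=\one_{\{s<u_k(x')\}}$. Since $|u_k|\le h/2$, we have $g=\one_E$ a.e.\ where $\chi\ne1$, and
\[
\int\eta\,d\Phi(-Dg)=\int_D\eta_0\,\Phi(z-\gr u_k)\,dy' .
\]
Therefore
\begin{align*}
\int_U\eta_0(\pi x)\Phi(\nu)\,d\mu
&\le\int_U(m_k*\eta_0)(\pi x)\,\Phi(\nu)\,d\mu-\int_D(m_k*\eta_0)\,J\,dx'\\
&\qquad+\frac{4L}{\varrho}\int_{\supp\eta}|g-\one_E|\,dx+\Lambda R^{n-1+\alpha}.
\end{align*}
As $k\to\infty$, we have $m_k*\eta_0\to\eta_0$ uniformly and $g\to\one_G$ in $L^1(\supp\eta)$. The integrals of $\Phi(\nu)$ cancel in the limit. Thus $\int\eta_0J$ is at most the right side of \eqref{eq:trunc}, and \eqref{eq:Jlow} completes the proof.
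\end{proof}

\subsection{A reverse type inequality}
We next bound the error term $|(E\triangle G)\cap U|$ by a truncated area. Let $\K\ne\{0\}$ be a closed cone. We call a vector $v\ne0$ \emph{$\delta$-transversal} if
\[
v\cdot\xi\ge\delta\,|v|\,|\xi|\qquad\text{for all }\xi\in\K .
\]
This forces $\delta\le1$. In this subsection $B_R=B_R(0)\Subset\Om$, $\Lambda R^\alpha\le c_0$, and
\[
A=\mu\big(B_R\cap\{\nu\notin\K\}\big).
\]

\begin{Lem}\label{lem:window}
Let $x,y\in B_{R/2}$ with $x\in S(E^c)$ and $y\in S(E)$. If $y-x$ is $\delta$-transversal, then
\[
|y-x|\le C_1\delta^{-1}A^{1/(n-1)},\qquad C_1=C_1(n,L).
\]
\end{Lem}

\begin{proof}
Let $r=\delta|y-x|/4$, so that $r\le R/4$. By Lemma \ref{lem:dens}, the sets $X=B_r(x)\setminus E$ and $Y=B_r(y)\cap E$ have measure at least $c_0r^n$. Since
\[
\int_{B_{2r}(y-x)}|X\cap(Y-v)|\,dv=|X|\,|Y|,
\]
there is $v\in B_{2r}(y-x)$ such that $Z=X\cap(Y-v)$ has measure at least $cr^n$. For unit vectors $\xi\in\K$ we have $v\cdot\xi\ge4r-2r>0$. In particular $v\neq0$.

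The set $Z$ has diameter at most $2r$. Hence the lines parallel to $v$ that meet $Z$ in positive length project onto a subset of $v^\perp$ of measure at least $cr^{n-1}$. On each such line, $\one_E=0$ on $Z$ and $\one_E=1$ on $Z+v$, and both sets lie in $B_R$. By (c), almost every such line has a crossing in $B_R$ with $\nu\cdot v<0$. At that crossing $\nu\notin\K$. Formula \eqref{eq:slice} gives $A\ge cr^{n-1}$, which is the claim.
\end{proof}

\begin{Cor}\label{cor:reverse}
Let $0\in\del E$ and let $z$ be a $2\delta$-transversal unit vector. Suppose that $A\le c_1(\delta R)^{n-1}$, where $c_1=(8C_1)^{1-n}$. Then the cylinder $U$ with $\varrho=\delta R/32$ and $h=R/4$ satisfies \eqref{eq:caps}, and
\begin{equation}\label{eq:reverse}
|(E\triangle G)\cap U|\le C_1\delta^{-1}A^{n/(n-1)} .
\end{equation}
\end{Cor}

\begin{proof}
Put $t=C_1\delta^{-1}A^{1/(n-1)}$. Then $t\le R/8$, and $U\subset B_{R/2}$.

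Let $y=x'+sz\in U$ with $s>R/8$. Then $|x'|\le\delta s/4$, so for unit vectors $\xi\in\K$ we have
\[
y\cdot\xi\ge\tfrac74\delta s\ge\delta|y| .
\]
Thus $y$ is $\delta$-transversal and $|y|>t$. Since $0\in S(E^c)$, Lemma \ref{lem:window} shows that $y\notin S(E)$. If $s<-R/8$, then $-y$ is $\delta$-transversal and $0\in S(E)$, so that $y\notin S(E^c)$. This proves \eqref{eq:caps}.

Consider a line with crossings $x_0,\dots,x_{2N}$, as in the proof of Lemma \ref{lem:trunc}. On this line $E$ and $G$ agree a.e.\ outside the segment $[x_0,x_{2N}]$. The segment is a point if $N=0$. Otherwise its length is at most $t$ by Lemma \ref{lem:window}, because its endpoints lie in $\del E$. Exactly $N$ of the crossings have $\nu\cdot z<0$, and at these $\nu\notin\K$. By \eqref{eq:slice},
\[
|(E\triangle G)\cap U|\le t\int_DN(x')\,dx'\le t\,\mu\big(U\cap\{\nu\cdot z<0\}\big)\le tA . \qedhere
\]
\end{proof}

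\section{Local Lipschitz Continuity}\label{sec:lip}

For $0<\kappa\le1$ and a fixed point $x_0$, we use the cones and the normalized truncated areas
\[
\K_\kappa=\Big\{\xi:\ \max_{i<n}|\xi_i|\le\kappa\,\xi_n\Big\},
\qquad
a(\kappa,R)=R^{1-n}\mu\big(B_R(x_0)\cap\{\nu\notin\K_\kappa\}\big).
\]
Here $\xi_1,\dots,\xi_n$ are the coordinates of $\xi$. Put $b=2\sqrt{2n}$.

\subsection{The main Lemma}
Widening the cone a little improves the truncated area by a power.

\begin{Lem}\label{lem:main}
Let $x_0\in\del E$, $B_R(x_0)\Subset\Om$ and $\Lambda R^\alpha\le c_0$. Let $\kappa,\delta>0$ and $\kappa'=\kappa+2b\delta\le1$. If $a(\kappa,R)\le c_1\delta^{n-1}$ and $0<r\le\delta R/64$, then
\begin{equation}\label{eq:mainlem}
a(\kappa',r)\le\frac{C}{\delta^3\omega(\delta)}\Big(\frac Rr\Big)^{n-1}\Big(a(\kappa,R)^{\frac n{n-1}}+\Lambda R^\alpha\Big).
\end{equation}
\end{Lem}

\begin{proof}
Assume $x_0=0$. Consider the $2(n-1)$ vectors
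\[
w=(\kappa+b\delta)e_n\pm e_i,\qquad i<n,
\]
and their directions $z=w/|w|$. Note that $|w|\le\sqrt2$.

A unit vector $\xi\in\K_\kappa$ has $\xi_n\ge n^{-1/2}$, so $w\cdot\xi\ge b\delta n^{-1/2}$. Hence each $z$ is $2\delta$-transversal to $\K_\kappa$.

Next let $\xi\notin\K_{\kappa'}$ be a unit vector and put $m=\max_{i<n}|\xi_i|$, so that $m>\kappa'\xi_n$. We claim that
\begin{equation}\label{eq:sep}
\min_w\,w\cdot\xi=(\kappa'-b\delta)\xi_n-m\le-b\delta\max(m,|\xi_n|).
\end{equation}
If $\xi_n\le0$, this follows from $\kappa'-b\delta\ge b\delta$ and $b\delta\le1$. If $\xi_n>0$, then $m>\kappa'\xi_n$ shows that the middle term is at most $-b\delta\xi_n$, and also at most $-b\delta m/\kappa'\le-b\delta m$. This proves \eqref{eq:sep}. Since $\max(m,|\xi_n|)\ge n^{-1/2}$, one of the directions $z$ satisfies $z\cdot\xi\le-2\delta$. Therefore
\begin{equation}\label{eq:cover}
\{\nu\notin\K_{\kappa'}\}\subset\bigcup_z\{\nu\cdot z\le-\delta\}.
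\end{equation}

For each $z$, apply Corollary \ref{cor:reverse} with $\K=\K_\kappa$, and insert \eqref{eq:reverse} in \eqref{eq:trunc}. The ball $B_r$ lies in $U\cap\{|x'|<\varrho/2\}$, so
\[
\delta\omega(\delta)\,\mu\big(B_r\cap\{\nu\cdot z\le-\delta\}\big)
\le C\delta^{-2}a(\kappa,R)^{\frac n{n-1}}R^{n-1}+\Lambda R^{n-1+\alpha}.
\]
Summing over $z$ and using \eqref{eq:cover} gives \eqref{eq:mainlem}.
\end{proof}

\subsection{De Giorgi's method}
We iterate Lemma \ref{lem:main} along scales that decrease doubly exponentially. Condition \eqref{eq:loglog} keeps the total widening of the cone small.

\begin{Prop}\label{prop:iter}
For each $0<\kappa\le1/2$ there is $\eps_0=\eps_0(n,L,\omega,\alpha,\kappa)>0$ with the following property. If $x_0\in\del^*E$, $B_R(x_0)\Subset\Om$, $a(\kappa,R)\le\eps_0$ and $\Lambda R^\alpha\le\eps_0^2$, then $\nu(x_0)\in\K_{2\kappa}$.
\end{Prop}

\begin{proof}
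Set
\[
\tau=\frac1{2n(n-1)},\qquad\lambda=\frac{\alpha\tau}2,\qquad
\eps_{j+1}=\eps_j^{1+\lambda},\qquad R_0=R,\qquad R_{j+1}=\eps_j^\tau R_j ,
\]
where $\eps_0^\tau\le1/3$. The function $\psi(s)=s^3\omega(s)$ is positive and nondecreasing on $(0,1)$, and $\psi(s)\le2Ls^3$. So the set $\{s\in(0,1):\psi(s)<\eps_j^\tau\}$ is an interval with left endpoint $0$. Let $\delta_j>0$ be twice its length. Then
\[
\sum_{j\ge0}\delta_j=2\int_0^1\#\{j\ge0:\ \psi(s)<\eps_j^\tau\}\,ds .
\]
Since $\eps_j^\tau\le\exp(-(1+\lambda)^j)$, the integrand is at most
\[
1+\frac{\log\log(3+1/\psi(s))}{\log(1+\lambda)},
\]
which is integrable by \eqref{eq:loglog}. For fixed $s$, the integrand vanishes once $\eps_0^\tau\le\psi(s)$. By dominated convergence we may take $\eps_0$ so small that $2b\sum_j\delta_j\le\kappa$. Then $\delta_j<1$, and by the definition of $\delta_j$,
\begin{equation}\label{eq:delta}
2L\delta_j^3\ge\delta_j^3\,\omega(\delta_j)\ge\eps_j^\tau .
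\end{equation}

Put $\kappa_j=\kappa+2b\sum_{i<j}\delta_i$, so that $\kappa_j\le2\kappa$. We prove by induction that
\begin{equation}\label{eq:ind}
a(\kappa_j,R_j)\le\eps_j,\qquad\Lambda R_j^\alpha\le\eps_j^{n/(n-1)} .
\end{equation}
For $j=0$ this follows from the hypothesis. Suppose it holds for $j$. By \eqref{eq:delta}, $\delta_j\ge c\,\eps_j^{\tau/3}$. For small $\eps_0$ we therefore have
\[
\eps_j\le c_1\delta_j^{n-1},\qquad\eps_j^\tau\le\delta_j/64,\qquad\Lambda R_j^\alpha\le c_0 .
\]
So Lemma \ref{lem:main} applies with $\delta=\delta_j$ and $r=R_{j+1}$. Together with \eqref{eq:delta} it gives
\[
a(\kappa_{j+1},R_{j+1})\le C\eps_j^{\frac n{n-1}-n\tau}=C\eps_j^{1+\frac1{2(n-1)}}\le\eps_{j+1}.
\]
The last inequality holds for small $\eps_0$, because $\lambda<\frac1{2(n-1)}$. Moreover
\[
\Lambda R_{j+1}^\alpha\le\eps_j^{\frac n{n-1}+2\lambda}\le\eps_{j+1}^{\frac n{n-1}} .
\]
This proves \eqref{eq:ind}.

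It follows that $a(2\kappa,R_j)\to0$. By (a), the $\mu$-proportion of $B_{R_j}(x_0)$ on which $\nu\notin\K_{2\kappa}$ tends to zero, and the averages of $\nu$ over these balls converge to $\nu(x_0)$. Since $\K_{2\kappa}$ is a closed convex cone, it contains $\nu(x_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}
We first prove the theorem under a hypothesis on the excess. This form is also needed in Section \ref{sec:sing}.

\begin{Thm}\label{thm:excess}
For each $0<\theta<1$ there is $\eps_*=\eps_*(n,L,\omega,\alpha,\theta)>0$ with the following property. If $B_r(x_0)\Subset\Om$ and $\Exc(x_0,r,e)+\Lambda r^\alpha\le\eps_*$, then $E$ is a $\theta$-subgraph in $B=B_{2r/3}(x_0)$ in the direction $e$.
\end{Thm}

\begin{proof}
Rotations do not change $L$ or $\omega$, so we may assume $e=e_n$. Let $\kappa=\theta/(2\sqrt n)$. A unit vector $\xi\notin\K_\kappa$ satisfies $|\xi-e_n|\ge\kappa/2$. Hence for $y\in\del^*E\cap B$,
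\[
(r/3)^{1-n}\mu\big(B_{r/3}(y)\cap\{\nu\notin\K_\kappa\}\big)\le\frac{3^{n-1}\eps_*}{\omega(\kappa/2)} .
\]
If $\eps_*$ is small, Proposition \ref{prop:iter} gives $\nu(y)\in\K_{2\kappa}$ for all these $y$. Writing $x=(x',x_n)$, we conclude that $|\nu'|\le\theta\nu_n$ in $B$. So $v\cdot D\one_E\le0$ in $B$ whenever $v_n\ge\theta|v'|$.

Let $E_1$ be the set of density points of $E$ in $B$. We may assume that it is not empty. Since $B$ is convex, mollification shows that if $x\in E_1$, $y\in B$ and $x_n-y_n\ge\theta|x'-y'|$, then $y\in E_1$. The function
\[
g(y')=\sup_{x\in E_1}\big(x_n-\theta|x'-y'|\big)
\]
is $\theta$-Lipschitz, and $B\cap\{y_n<g(y')\}\subset E_1\subset\{y_n\le g(y')\}$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By \eqref{eq:flat} and Lemma \ref{lem:cacc}, $\Exc(x_0,3r/4,e)\le C\eps$. For small $\eps$ we may apply Theorem \ref{thm:excess} in $B_{3r/4}(x_0)$.
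\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:partial}]
Let $x_0\in\del^*E$ and $0<\theta<1$. By (a), condition \eqref{eq:flat} holds with $e=\nu(x_0)$ for small $r$. So $E$ is a $\theta$-subgraph in $B_{r/2}(x_0)$ in the direction $\nu(x_0)$. It follows that $|\nu-\nu(x_0)|\le\theta$ holds $\mu$-a.e.\ in this ball. By (a) it then holds at every point of $\del^*E$ in the ball.
\end{proof}

\subsection{Sharpness of the structure condition}
Strict convexity is necessary for Theorem \ref{thm:main1}, even when $\Lambda=0$. Suppose that $\Phi(\xi+\zeta)=\Phi(\xi)+\Phi(\zeta)$ for unit vectors $\xi\neq\zeta$. Then some $\sigma\in W$ satisfies $\sigma\cdot\xi=\Phi(\xi)$ and $\sigma\cdot\zeta=\Phi(\zeta)$. A staircase with normals $\xi$ and $\zeta$ is calibrated by $\sigma$, so it is a minimizer. It can be arbitrarily flat, but it is not a $\theta$-subgraph for $\theta<|\xi-\zeta|/2$.

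For almost minimizers, strict convexity alone is not sufficient.

\begin{Prop}\label{prop:sharp}
There are a norm $\Phi$ on $\R^2$, with $\log\log(3+1/\omega(s))\le C/s$ for $0<s\le1$, and a number $\Lambda$ such that the following holds. For every $\eps>0$, some $(\Lambda,1)$-minimizer $E$ satisfies \eqref{eq:flat} in a ball $B_r(0)$ but is not a Lipschitz subgraph in $B_{r/2}(0)$ in any direction.
\end{Prop}

\begin{proof}
Write $v(\phi)=(\cos\phi,\sin\phi)$ and $w_i=\exp(-\exp(2^i))$. Define
\[
\Phi_k(\xi)=\sum_{i=1}^kw_i\sum_{j=0}^{2^i-1}\big|\xi\cdot v(\pi j2^{-i})\big|,\qquad\Phi=\lim_{k\to\infty}\Phi_k .
\]
Let $\xi,\zeta$ be unit vectors with $|\xi-\zeta|\ge s$, and let $i$ be the least index with $\pi2^{-i}\le s/4$. One of the vectors $v=\pm v(\pi j2^{-i})$ is within $s/4$ of $(\xi-\zeta)/|\xi-\zeta|$. It satisfies $\xi\cdot v\ge s/4$ and $\zeta\cdot v\le-s/4$. Hence $\omega(s)\ge w_is/2$ with $2^i\le8\pi/s$, which gives the bound on $\omega$.

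Fix $k\ge7$, and put $N=2^k$ and $\vartheta=\pi/N$. Let $r_1=1/N$ and $r_{j+1}=r_j^2$ for $1\le j<N$, with the conventions $r_0=\infty$ and $r_{N+1}=0$. The norm $\Phi_k$ is linear on each sector between $v(j\vartheta)$ and $v((j+1)\vartheta)$. The seminorm $\Phi-\Phi_k$ has Lipschitz constant at most
\[
\sum_{i>k}2^iw_i\le N^{-2^{N-1}}=r_N .
\]

Let $\phi$ be the even continuous function that equals $j\vartheta$ on $[2r_{j+1},r_j]$ for $0\le j\le N$ and is affine on each $[r_j,2r_j]$, $1\le j\le N$. Then $|\phi'|\le1/r_N$. Define the curve $\gamma(s)=\int_0^sv(\phi(t))\,dt$.

We claim that for each interval $I$ of length $\ell$ there is $j<N$ such that
\begin{equation}\label{eq:sector}
\big|\{s\in I:\ \phi(s)\notin[j\vartheta,(j+1)\vartheta]\}\big|\le\min(16\ell^2,\,8r_1\ell).
\end{equation}
If $\sup_I|s|\le r_{N-1}$, take $j=N-1$, and the set is empty. Otherwise choose $j\le N-2$ with $r_{j+1}<\sup_I|s|\le r_j$. The set in \eqref{eq:sector} then lies in $\{|s|<2r_{j+1}^2\}$, and it is empty unless $\ell\ge r_{j+1}/2$. This proves \eqref{eq:sector}.

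Taking scalar products with $v(j\vartheta)$, we deduce from \eqref{eq:sector} that $|\gamma(s)-\gamma(s')|\ge|s-s'|/2$. So $\gamma$ is a properly embedded $C^1$ curve. It lies in the strip $\{|x_2|\le2r_1\}$. Let $E$ be the region below it, whose outer normal at $\gamma(s)$ is $v(\phi(s)+\pi/2)$.

Let $B$ be a ball of radius $r$ that meets the curve. Then $\gamma^{-1}(B)$ lies in an interval $I$ of length $\ell\le4r$. Outside the set in \eqref{eq:sector}, the normals at $\gamma(I)$ lie in a single sector. Let $\sigma_1$ be the gradient of $\Phi_k$ in that sector. Let $\sigma_2$ be a subgradient of $\Phi-\Phi_k$ at the normal $\nu_0$ of some point of $\gamma(I)$. Then $\sigma=\sigma_1+\sigma_2\in W$, and outside the set in \eqref{eq:sector},
\[
\Phi(\nu)-\sigma\cdot\nu\le2r_N|\nu-\nu_0|\le2\ell .
\]
On that set the left side is at most $2L$. Thus $\int_B(\Phi(\nu)-\sigma\cdot\nu)\,d\mu\le\Lambda r^2$, with $\Lambda$ independent of $k$. If $E\triangle F\Subset B$, the divergence theorem gives $\int_B\sigma\cdot\nu\,d\mu\le P_\Phi(F;B)$. Hence $E$ is a $(\Lambda,1)$-minimizer.

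Finally take $r=\sqrt{r_1}$, $x_0=0$ and $e=e_2$. The left side of \eqref{eq:flat} is at most $(8+\Lambda)\sqrt{r_1}$, which tends to zero as $k\to\infty$. In $B_{r/2}(0)$ the normal equals $e_2$ on one segment of $\del E$ and $-e_2$ on another. This is impossible for a Lipschitz subgraph.
\end{proof}

\section{The singular set}\label{sec:sing}

In this section $\Phi$ also satisfies \eqref{eq:beta}, and constants may depend on $M$.

\subsection{A Caccioppoli type inequality with translations}
The next lemma limits the number of small balls in which the excess is large.

\begin{Lem}\label{lem:count}
Let $B_R=B_R(x_0)\Subset\Om$ and $t,\rho>0$. Let $\eta\in C^\infty_c(B_R)$ satisfy $t|\gr\eta|\le1/4$ and $\eta=1$ on $B_{\rho+3t}$. If $y_1,\dots,y_N\in B_\rho$ have mutual distances at least $t$, then
\begin{equation}\label{eq:count}
t^{n-1}\sum_{i=1}^N\Exc(y_i,t/2)\le C\int(t|\gr\eta|)^{1+\beta}\,d\mu+C\Lambda R^{n-1+\alpha}.
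\end{equation}
\end{Lem}

\begin{proof}
For $|z|<t$, the map $\Psi_z(x)=x+\eta(x)z$ is a diffeomorphism that equals the identity outside $\supp\eta$. Put $E_z=\Psi_z(E)$. By (d),
\[
P_\Phi(E_z;B_R)=\int_{B_R}\Phi(\nu+w_z)\,d\mu,
\qquad w_z=(z\cdot\gr\eta)\nu-(z\cdot\nu)\gr\eta .
\]
Here $w_{-z}=-w_z$ and $|w_z|\le2t|\gr\eta|\le1/2$. Pairing $z$ with $-z$ and using \eqref{eq:beta}, we obtain
\begin{equation}\label{eq:second}
\frac1{|B_t|}\int_{|z|<t}P_\Phi(E_z;B_R)\,dz\le P_\Phi(E;B_R)+C\int(t|\gr\eta|)^{1+\beta}\,d\mu .
\end{equation}

Let $f=|B_t|^{-1}\int_{|z|<t}\one_{E_z}\,dz$ and $V=B_{\rho+t}$. In $V$ we have $E_z=E+z$. Hence, for a.e.\ $x\in V$,
\[
-\gr f(x)=\frac1{|B_t|}\int_{B_t(x)}\nu\,d\mu ,
\]
and by Fubini's theorem
\[
\int_{|z|<t}P_\Phi(E_z;V)\,dz=\int_V\int_{B_t(x)}\Phi(\nu)\,d\mu\,dx .
\]
On $B_R\setminus V$ we use Jensen's inequality from (b). Altogether,
\begin{equation}\label{eq:avg}
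\Phi(-Df)(B_R)\le\frac1{|B_t|}\int_{|z|<t}P_\Phi(E_z;B_R)\,dz-\frac1{|B_t|}\int_VQ(x)\,dx,
\end{equation}
where
\[
Q(x)=\int_{B_t(x)}\Phi(\nu)\,d\mu-\Phi\Big(\int_{B_t(x)}\nu\,d\mu\Big)\ge0 .
\]
By \eqref{eq:comp1}, \eqref{eq:second} and \eqref{eq:avg}, the quantity $|B_t|^{-1}\int_VQ$ is at most the right side of \eqref{eq:count}.

Write $\int_{B_t(x)}\nu\,d\mu$ as a nonnegative multiple of a unit vector $e$. By \eqref{eq:support},
\[
Q(x)=\int_{B_t(x)}\big(\Phi(\nu)-\sigma_e\cdot\nu\big)\,d\mu\ge\int_{B_t(x)}\omega(|\nu-e|)\,d\mu .
\]
So $Q\ge(t/2)^{n-1}\Exc(y_i,t/2)$ on $B_{t/2}(y_i)$. These balls are disjoint and contained in $V$, and \eqref{eq:count} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}
For $0<\theta<1$, let $\Sigma_\theta$ be the set of points of $\del E\cap\Om$ near which $E$ is not a $\theta$-subgraph in any direction. It is relatively closed in $\Om$. If $x\in\del E\cap\Om$ belongs to no $\Sigma_\theta$, then the essential oscillation of $\nu$ on $B_r(x)$ tends to zero with $r$, and so $x\in\del^*E$. Together with Corollary \ref{cor:partial}, this gives
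\begin{equation}\label{eq:incl}
\Sigma\subset\Om\cap\del E\setminus\del^*E\subset\bigcup_{j\ge2}\Sigma_{1/j}.
\end{equation}

Fix $\theta$, a compact set $K\subset\Sigma_\theta$ and a number $k\ge4$. Choose $\rho_0$ so small that $B_{8\rho_0}(x)\Subset\Om$ for all $x\in K$ and
\[
\Lambda(8\rho_0)^\alpha\le\min(c_0,\ \eps_*/2,\ k^{-2}).
\]
Let $x_0\in K$, $\rho\le\rho_0$ and $t=\rho/k$. By Theorem \ref{thm:excess}, every $y\in K$ has $\Exc(y,t/2)\ge\eps_*/2$. Apply Lemma \ref{lem:count} with $R=4\rho$, with $\eta=1$ on $B_{2\rho}(x_0)$, and with $|\gr\eta|\le1/\rho$. Lemma \ref{lem:dens} gives $\mu(B_{4\rho}(x_0))\le C\rho^{n-1}$. So a $t$-separated subset of $K\cap B_\rho(x_0)$ has at most
\[
C\eps_*^{-1}k^{n-1}\big(k^{-1-\beta}+k^{-2}\big)\le C_\theta k^{n-2-\beta}
\]
points, where $C_\theta\ge1$ does not depend on $k$. Taking a maximal such subset, we cover $K\cap B_\rho(x_0)$ by $C_\theta k^{n-2-\beta}$ balls of radius $\rho/k$ with centres in $K$. Iterating this covering gives
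\[
\dim_\HH K\le n-2-\beta+\frac{\log C_\theta}{\log k}.
\]
Letting $k\to\infty$ and using \eqref{eq:incl}, we obtain the bound on the dimension.

If $\Lambda=0$, then $\rho_0$ does not depend on $k$. The same covering with $\rho=\rho_0$ and $k\to\infty$ shows that $\HH^{n-2-\beta}(K)<\infty$. This applies to compact subsets of $\Sigma$, since $\Sigma\subset\Sigma_{1/2}$.

Finally let $n=3$, $\beta=1$ and $y\in\del E\cap\Om$. For large $k$ and small $t$, take $\eta\in C_c^\infty(B_{kt}(y))$ with $\eta=1$ on $B_{4t}(y)$ and
\[
|\gr\eta(x)|\le\frac{C}{|x-y|\log k}.
\]
Summing over dyadic annuli and using Lemma \ref{lem:dens}, we find $\int|\gr\eta|^2d\mu\le C/\log k$. Lemma \ref{lem:count}, with $\rho=t$, $R=kt$ and the single point $y$, gives
\[
\Exc(y,t/2)\le\frac C{\log k}+C\Lambda k^{2+\alpha}t^\alpha .
\]
Letting $t\to0$ and then $k\to\infty$ shows that $\Exc(y,r)\to0$ as $r\to0$. By Theorem \ref{thm:excess}, every $\Sigma_\theta$ is empty. By \eqref{eq:incl} and Corollary \ref{cor:partial}, $\del E\cap\Om$ is locally a Lipschitz graph with continuous normal. Hence it is of class $C^1$. \qed

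\medskip
Corollary \ref{cor:lp} follows from Theorem \ref{thm:main2} and Remark \ref{rem:examples}.

\subsection{Concluding Remarks}
\begin{enumerate}
\item Minimality was used in one ball at a time, and $\Phi$ entered the estimates only through $L$, $M$ and $\omega$. So the results remain true if the anisotropy in \eqref{eq:min} depends on the centre of the ball. It suffices that $L$ and $M$ be uniform and that the moduli of convexity have a common nondecreasing lower bound satisfying \eqref{eq:loglog}. This covers minimizers of $\int_{\del^*E}\Phi(x,\nu_E)\,d\HH^{n-1}$ with H\"older dependence on $x$.

\item We do not prove that the graph in Theorem \ref{thm:main1} is of class $C^1$, except when $n=3$ and $\beta=1$. In general we obtain continuity of the normal outside a set of dimension at most $n-2-\beta$. For degenerate convex non-parametric integrands, Mooney \cite{Moo} has shown that Lipschitz minimizers need not be $C^1$.

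\item The example in Proposition \ref{prop:sharp} has $\Lambda>0$. We do not know whether strict convexity alone suffices for exact minimizers when $n\ge3$. Nor do we know whether the bound $n-2-\beta$ is optimal. Singularities do occur for $n\ge4$, even for elliptic anisotropies \cite{Mor}.
\end{enumerate}

\end{document}
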